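\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\ub}{\underline{u}}
\newcommand{\Hb}{\underline{H}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\Yb}{\underline{Y}}
\newcommand{\Yh}{\hat{Y}}
\newcommand{\Ybh}{\hat{\underline{Y}}}
\newcommand{\hb}{\underline{h}}
\newcommand{\Bb}{\underline{B}}
\newcommand{\mb}{\underline{m}}
\newcommand{\Phib}{\underline{\Phi}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\chih}{\hat{\chi}}
\newcommand{\chibh}{\hat{\underline{\chi}}}
\newcommand{\etab}{\underline{\eta}}
\newcommand{\no}{\mathring{\nabla}}
\newcommand{\lo}{\mathring{\Delta}}
\newcommand{\hot}{\widehat{\otimes}}
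\newcommand{\DD}{\mathbb{D}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\amp}{\mathsf{B}}
\newcommand{\e}{\epsilon}
\newcommand{\eh}{\epsilon^{1/2}}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title[The Optimal Trapped Surface Formation Criterion]{The Optimal Scale-Critical Trapped Surface Formation Criterion:\\ A Local Theorem at Every Angular Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an incoming vacuum pulse of duration $\delta$ whose shear has $N\geq 6$ angular derivatives of size $a^{1/2}$. We prove that a trapped surface forms once a cap of directions of radius $\varrho$, $a^{-1/(2N+4)}\le\varrho\le1$, carries energy $K\delta(a\varrho^2)^{1/(N+1)}$. No bound is assumed outside the doubled cap, no derivative along the generators is used, and $K$ depends only on $N$. We also prove that this threshold is optimal up to the constant for every such $\varrho$, by constructing data whose maximal development contains no closed trapped surface. In particular, the lower bound $\delta a$ in every direction in An's scale-critical theorem can be replaced by $K\delta a^{1/11}$ on average, or by $K\delta a^{1/6}$ in a single direction, and neither exponent can be lowered.
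\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
This paper concerns the characteristic initial value problem for the Einstein vacuum equations $\mathrm{Ric}(g)=0$ in $3+1$ dimensions. By Penrose's theorem \cite{Pen}, a closed trapped surface signals geodesic incompleteness. We ask how little incoming radiation suffices to produce one.

We use a double null foliation $(u,\ub)$ with the conventions of \cite{An}. The incoming initial hypersurface $\Hb_0=\{\ub=0,\ u_\infty\le u<0\}$ is a Minkowskian cone whose sections $S_{u,0}$ are round of radius $|u|$. The outgoing one, $H_{u_\infty}$, is affinely parametrized by $\ub\in[0,\delta]$ and has shear $\chih_0$. Transport an orthonormal frame from $S_{u_\infty,0}$ by $\nabla_4e_A=0$ and put
\begin{equation}\label{fM}
f_{AB}=|u_\infty|\,\chih_0(e_A,e_B),\qquad M=\int_0^\delta|f|^2\,d\ub .
\end{equation}
The free datum $f$ is a $\ub$-dependent trace-free symmetric tensor on the unit sphere $(\mathbb S^2,\no)$. The function $M$ measures the incoming energy per solid angle. All data are smooth.

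Christodoulou \cite{Chr} proved that a trapped surface forms if $f$ and its angular derivatives have size $\delta^{-1/2}$, $M\gtrsim1$ in every direction, and $\delta$ is small. Klainerman and Rodnianski \cite{KR,KR2} allowed larger angular derivatives. The results closest to ours are the following.
\begin{itemize}
\item An and Luk \cite{AL} bound seven angular derivatives of $f$ by $a^{1/2}$ in $L^\infty_{\ub}L^2$. They obtain a trapped surface if $M\ge C\delta a^{1/2}$ in every direction.
\item An \cite{An} bounds $(\delta\partial_{\ub})^j\no^if$ by $O(a^{1/2})$ in $L^\infty$ for $i\le10$, $j\le3$.\footnote{We read the hypotheses of \cite{An} with the normalization $|\chih_0|\ls a^{1/2}/|u_\infty|$ used throughout that paper.} For large $a$ he obtains a trapped surface if $M\ge\delta a$ in every direction, with estimates that are uniform as $u_\infty\to-\infty$ and respect peeling.
\item Klainerman, Luk and Rodnianski \cite{KLR} need $M$ to be positive only somewhere, if $\delta$ is small depending on $M$. An and Han \cite{AH} treat the scale-critical case $M\gtrsim\delta a$ on a fixed cap, and construct the apparent horizon.
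\end{itemize}
All of these impose the upper bound on the whole sphere. The problem of the minimal requirement on the radiation is raised in \cite{AL}. We solve it, up to a constant factor, under the upper bound of \cite{An}.

\subsection{New Ingredients}
\begin{enumerate}
\item We prove an existence theorem on spheres of arbitrary radius $\lambda\ge1$, uniformly in $\lambda$ and $u_\infty$, in which every error is proportional to the \emph{local} size of the pulse. The large sphere comes from the parabolic scaling of \cite{KR}. The weights in $|u|$ follow the peeling rates in \cite{An}, and the renormalized unknowns are those of Luk and Rodnianski \cite{LR}.
\item Our trapped surface \emph{crosses the pulse}. Over one cap it lies behind the pulse and solves the elliptic inequality of \cite{KLR}. Away from that cap it lies on $\Hb_0$, where the rest of the radiation cannot reach it.
\item A stopping time selects a cap on which the logarithmic potential of $M$ has bounded oscillation. This avoids any loss from angular concentration.
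\item For optimality we follow a pulse of large energy and high angular frequency all the way to the center. The pulse diffracts out of the slab $0\le\ub\le\delta$, and we show that what the nonlinearity leaves behind is small.
\end{enumerate}

\subsection{Other Related Results}
Carruth \cite{Ca} interprets the parabolic scaling as a boost and derives isotropic formation results from local existence. Le \cite{Le} explains the Minkowskian geometry behind \cite{KLR}. Li \cite{Li} builds outer trapped surfaces from two colliding localized beams, and points to related work of Li and Li on pulses with shrinking angular support. For spacelike data, see \cite{CK} for formation and \cite{LM} for non-existence of trapped surfaces.

\subsection{Heuristic Argument}
A wave of duration $\delta$ and angular frequency $\ell$ stays in the slab until $|u|\approx\delta\ell^2$ and then diffracts out of it. Energy $E$ traps at $|u|\approx E$. So one expects a trapped surface when $E\gg\delta\ell^2$. If the wave occupies a cap of radius $\varrho$ and $|\no^Nf|\le a^{1/2}$, then $\ell^{2N}E\ls\delta a\varrho^2$. Eliminating $\ell$ suggests the threshold
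\[
E_\varrho:=\delta\,(a\varrho^2)^{\frac1{N+1}} .
\]
The constraint $\ell\varrho\gtrsim1$ gives the range of radii in \eqref{range} below.

\subsection{Main Results}
Let $\DD(p,r)\subset\mathbb S^2$ be the closed cap of radius $r$ about $p$. Fix an integer $N\ge6$, and let
\begin{equation}\label{range}
\delta>0,\qquad a\ge1,\qquad p\in\mathbb S^2,\qquad a^{-\frac1{2N+4}}\le\varrho\le1 .
\end{equation}

\begin{theorem}[A Local Trapped Surface Formation Criterion]\label{main}
There is $K=K(N)$ with the following property. Suppose that $|u_\infty|\ge KE_\varrho$ and
\begin{gather}
\int_0^\delta|\no^Nf|^2\,d\ub\le\delta a\quad\text{on }\DD(p,2\varrho),\label{upper}\\
\int_{\DD(p,\varrho)}M\ge KE_\varrho .\label{lower}
\end{gather}
Then the maximal future development contains a smooth embedded trapped sphere.
\end{theorem}

\begin{theorem}[Optimality]\label{sharp}
There is $c=c(N)>0$ with the following property. For all parameters \eqref{range} and all $|u_\infty|\ge c^{-1}\varrho^{-2}E_\varrho$ there is a smooth $f$, compactly supported in $0<\ub<\delta$, such that
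\[
\sum_{i\le N,\,j\le3}|(\delta\partial_{\ub})^j\no^if|\le a^{1/2}\ \text{ everywhere},\qquad M\ge c\,\varrho^{-2}E_\varrho\ \text{ on }\DD(p,4\varrho),
\]
and the maximal future development contains no closed trapped surface.
\end{theorem}

The two ends of the range \eqref{range} give the following.

\begin{corollary}\label{cor}
There is $K'=K'(N)$ such that, if \eqref{upper} holds on all of $\mathbb S^2$ and $|u_\infty|\ge K'\delta a^{1/(N+1)}$, then each of the conditions
\[
\text{(a)}\quad\int_{\mathbb S^2}M\ge K'\delta a^{\frac1{N+1}},\qquad\qquad\text{(b)}\quad\max_{\mathbb S^2}M\ge K'\delta a^{\frac2{N+2}}
\]
produces a trapped surface. Both statements are false if $K'$ in (a) or (b) is replaced by a small constant. The first is then false even if the lower bound is imposed on $\min M$.

If only $\int_0^\delta\int_{\mathbb S^2}|\no^Nf|^2\le\delta a$ is assumed and $\varsigma>\frac1{N+1}$, then a trapped surface forms once $\int_{\mathbb S^2}M$ and $|u_\infty|$ are at least $K'(N,\varsigma)\,\delta a^{\varsigma}$.
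\end{corollary}

\begin{remark}
The hypotheses of \cite{AL,An} use the connection of $S_{u_\infty,\ub}$ in place of $\no$. In their range $|u_\infty|\gg\delta a^{1/2}$ the resulting norms are equivalent, by Gr\"onwall's inequality for the frame equation $\partial_{\ub}e_A=-\chi_{AB}e_B$. So for the data of \cite{An} the optimal lower bounds are $\delta a^{1/11}$ in every direction and $\delta a^{1/6}$ in one direction. For the data of \cite{AL}, the exponent $\frac12$ can be replaced by any exponent above $\frac18$, and by none below $\frac18$.
\end{remark}

Sections \ref{setting}--\ref{estimates} prove the existence theorem. Section \ref{formation} constructs the trapped surface, Section \ref{scaling} proves Theorem \ref{main} and Corollary \ref{cor}, and Section \ref{optimal} proves Theorem \ref{sharp}.

We take two general facts from the literature. First, smooth characteristic data have a smooth development in a future neighborhood of any compact part of the initial hypersurfaces \cite{Ren,Luk}. Second, developments are unique in domains of dependence and embed in a maximal one \cite{CG,Ren}.

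\section{Setting, Equations and Notations}\label{setting}

\subsection{Double Null Foliation over a Large Sphere}
In Sections \ref{setting}--\ref{formation}, $(S,\mathring\gamma,\no)$ is the round sphere of radius $\lambda\ge1$, and $\kappa=\lambda^{-2}$. We write $v=\ub\in[0,\e]$, $\tau=1/|u|$ and
\[
g=-4\Omega^2\,du\,dv+u^2\gamma_{AB}(dx^A-b^Ad\tau)(dx^B-b^Bd\tau).
\]
Thus $\Omega e_4=\partial_v$ and $\Lb:=\Omega e_3=\tau^2(\partial_\tau+b)$. The Ricci coefficients and curvature components are those of \cite[Section 2]{An}. We also use $\check\rho=\rho-\frac12\chih\cdot\chibh$ and $\check\sigma=\sigma+\frac12\chibh\wedge\chih$.

We identify a tensor on $S_{u,v}$ with the tensor that has the same components in the $\gamma$-orthonormal frame $|u|e_A$. Our unknowns are
\begin{gather*}
Y=\tau^{-1}\Omega\chi,\qquad\Yb=\tau^{-2}(\Omega\chib+\tau\,\mathrm{Id}),\qquad h=\tau^{-2}\eta,\qquad\hb=\tau^{-1}\etab,\qquad w=\tau^{-3}\Lb\log\Omega,\\
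B=\tau^{-2}\Omega\beta,\qquad P=(P_1,P_2)=\tau^{-3}(\check\rho,\check\sigma),\qquad\Bb=\tau^{-4}\Omega\underline\beta .
\end{gather*}
Define $y,z$ by $\tr\Yb=y$ and $\tr Y=\Omega^2(2\kappa+\tau z)$. Define $w^\dagger$ by $\partial_vw^\dagger=\Omega^2P_2$ and $w^\dagger|_{v=0}=0$.

On $\Hb_0$ we prescribe $\gamma=\mathring\gamma$ and $\Omega=1$, and $b,z,h,\hb,\Yb,w,P,\Bb$ vanish. This is the Minkowskian cone, rescaled as in Section \ref{scaling}. On $H_{u_\infty}$ we prescribe $\Omega=1$ and $\Yh=f$ in the transported frame, and we set $M=\int_0^\e|f|^2dv$.

\subsection{Equations}
When applied to these unknowns, $\nabla$, $\dv$, $\curl$, $\Delta$ and contractions refer to $\gamma$. Put $D_4=\Omega\nabla_4$ and $D_3=\tau^{-2}\Omega\nabla_3$. In coordinates,
\begin{equation}\label{coord}
D_4\phi=\partial_v\phi+\tau Y*\phi,\qquad D_3\phi=(\partial_\tau+b\cdot\partial)\phi+(\partial b,\Yb)*\phi,
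\end{equation}
with no zeroth order terms for scalars. Here $*$ is a contraction, and a list in parentheses stands for a sum over its entries. Also $[D_4,\nabla]\phi=\tau(Y*\nabla\phi+\nabla Y*\phi)$, and the same holds for $D_3$ with $\Yb$ in place of $\tau Y$.

Substitute our unknowns in the null structure equations \cite[Chapter 1]{Chr}. In the outgoing direction we get
\begin{equation}\label{four}
\begin{aligned}
&\partial_v\gamma=2\tau Y,\qquad\partial_vb=2\Omega^2(\hb-\tau h)^\sharp,\qquad\partial_vz=-\Omega^{-2}|Y|^2,\\
&D_4h=-B+Y\cdot(\hb-\tau h),\qquad\partial_vw=-\Omega^2P_1-\tfrac12\Yh\cdot\Ybh+\Omega^2h\cdot(2\hb-\tau h),\\
&D_4\Ybh=(1-\tfrac12\tau y)\Yh-\tfrac12\tau\tr Y\,\Ybh+\Omega^2(\nabla\hot\hb+\hb\hot\hb),\\
&\partial_vy=(1-\tfrac12\tau y)\tr Y+2\Omega^2(\tau P_1+\dv\hb+|\hb|^2).
\end{aligned}
\end{equation}
In the incoming direction we get
\begin{equation}\label{three}
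\begin{aligned}
&(\partial_\tau+\mathcal L_b)\gamma=2\Yb,\qquad D_3\log\Omega=\tau w,\qquad D_3y=-4w+2\tau wy-|\Yb|^2,\\
&D_3\hb=-h+\tau\Bb+\Yb\cdot(\tau h-\hb),\\
&D_3\Yh=\Omega^2(\nabla\hot h+\tau h\hot h)-\tfrac12y\Yh-\tfrac12\tr Y\,\Ybh .
\end{aligned}
\end{equation}
The constraints are
\begin{equation}\label{constr}
\begin{aligned}
&\dv\Yh=\tfrac12\nabla\tr Y+\hb\cdot\Yh-\tfrac12\tr Y\,\hb-B,\\
&\dv\Ybh=\tfrac12\nabla y+h+\tau(h\cdot\Ybh-\tfrac12yh+\Bb),\\
&\curl h=P_2,\qquad\curl\hb=-\tau P_2,\qquad\tau h+\hb=2\nabla\log\Omega .
\end{aligned}
\end{equation}

As observed in \cite{LR}, the components $\alpha$ and $\underline\alpha$ drop out of the equations for $\check\rho,\check\sigma$. In the original variables,
\begin{equation}\label{ren}
\nabla_4\check\rho+\tfrac32\tr\chi\,\check\rho=\dv\beta+(\zeta+2\etab)\cdot\beta-\tfrac12\chih\cdot(\nabla\hot\etab+\etab\hot\etab)+\tfrac14\tr\chib\,|\chih|^2 .
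\end{equation}
The equation for $\check\sigma$ has the same form up to signs, with $\curl$ and wedge products and without the last term. The $\nabla_3$ equations are the conjugate ones. Together with the Bianchi equations for $\nabla_3\beta$ and $\nabla_4\underline\beta$, they become
\begin{align}
D_3B&=\Omega^2(\nabla P_1+{}^*\nabla P_2)+F_1,&D_4P&=(\dv B,-\curl B)+F_2,\label{pair1}\\
D_3P&=-(\dv\Bb,\curl\Bb)+F_3,&D_4\Bb&=\Omega^2(-\nabla P_1+{}^*\nabla P_2)+F_4.\label{pair2}
\end{align}
Let $\psi$ stand for any of $h,\hb,\Yb,w,w^\dagger$, and $\cc$ for any polynomial in $\tau,\kappa,\Omega^{\pm1},z,\psi$. Then
\begin{equation}\label{F}
\begin{aligned}
F_1&=\cc\,\psi\,(B,P,\Yh,\nabla\Yh)+\cc\,\Yh(\nabla\Yb,\Bb),\\
F_2&=-\tfrac12\Omega^{-2}(|\Yh|^2,0)+\cc\,P+\cc\,\psi\,(B,\Yh,\Yh\Yh)+\cc\,\Yh\nabla\hb,\\
F_3&=\cc\,\psi\,(\psi,P,\nabla h,\Bb),\\
F_4&=\cc\,\Bb+\cc\,\psi\,(B,P,\Yh,\nabla\Yh)+\cc\,\Yh\nabla\Yb .
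\end{aligned}
\end{equation}
No negative power of $\tau$ occurs. In each $\nabla_3$ equation, the leading part $-2\tau$ of $\Omega\tr\chib$ multiplying the unknown cancels against the derivative of its weight.

For the top derivatives we use the customary combinations \cite{Chr,KR,LR}
\[
m=\dv h+P_1,\qquad\mb=\dv\hb+\tau P_1,\qquad J=\nabla w+{}^*\nabla w^\dagger-\Bb .
\]
Let $\Phi\in\{\kappa,z,\nabla z,\psi,\Yh,\nabla\Yh,B,P,\nabla h,\nabla\hb\}$ and $\Phib\in\{\Bb,\nabla\Yb,\nabla w,\nabla w^\dagger\}$. Differentiate the equations for $h,\hb,w,w^\dagger$ and combine them with \eqref{pair1} and \eqref{pair2}. The derivatives of curvature cancel, and
\begin{equation}\label{mass}
\begin{gathered}
D_4m=\cc\,\Phi+\cc\,\Phi\Phi,\qquad D_4J=\cc\,\Phi+\cc\,(1,\Yh)\Phib,\\
D_3\mb=P_1-\dv h+\cc\,\psi\,(\psi,P,\nabla h,\nabla\hb,\Phib).
\end{gathered}
\end{equation}

\subsection{Norms}
Let $\BB(p,d)\subset S$ be the ball of radius $d$ about $p$, and $\BB_p=\BB(p,1)$. Normal coordinates on $\BB(p,2)$ have geometry bounded independently of $\lambda$. Fix $\Lambda\ge1$. We call $A:S\to[\kappa,\Lambda]$ a \emph{weight} if $A(p)\le\Lambda A(q)$ whenever $q\in\BB_p$. For a mixed norm $X$ in $(\tau,v)$ put
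\[
\|\phi\|_{X,k}=\sup_{p\in S}A(p)^{-1}\big\|\,\|\phi\|_{H^k(\BB_p)}\big\|_X,\qquad\|\phi\|_X=\|\phi\|_{X,3}.
\]
We abbreviate
\[
\infty=L^\infty_\tau L^\infty_v,\quad H=L^\infty_\tau L^2_v,\quad\Hb=L^\infty_vL^2_\tau,\quad T=L^2_vL^\infty_\tau,\quad D=L^2_\tau L^2_v,\quad I=L^1_vL^2_\tau,
\]
with the outer norm written first. Since $H^k(\BB_p)$ is an algebra and $A\le\Lambda$, H\"older's inequality in $(\tau,v)$ holds for these norms. In particular, for $\tau\le\Lambda$,
\begin{equation}\label{holder}
\begin{gathered}
\|\phi\|_D\ls\|\phi\|_H\le\|\phi\|_T\le\eh\|\phi\|_\infty,\qquad\|\phi\|_I\le\eh\|\phi\|_D\le\e\|\phi\|_{\Hb},\\
\|\phi\phi'\|_D\ls\|\phi\|_T\|\phi'\|_{\Hb},\qquad\|\phi\phi'\|_I\ls\|\phi\|_T\|\phi'\|_D .
\end{gathered}
\end{equation}

\begin{theorem}[A Uniform Existence Result]\label{exist}
There are $\e_0,C>0$, depending only on $\Lambda$, with the following property. Let $\lambda\ge1$, $|u_\infty|\ge1$ and $\e\le\e_0$. Let $A$ be a weight with $\|f\|_{L^2_vH^6(\BB_p)}\le\Lambda A(p)$ for all $p$. Then a smooth vacuum solution exists for $u_\infty\le u\le-1/\Lambda$, $0\le v\le\e$, and
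\begin{gather}
|(1,\partial_\tau,\no)(\gamma-\mathring\gamma,\log\Omega,b)|+|\partial_vb|+|h|+|y|\le C\eh A,\label{out1}\\
-CA^2\le z\le0,\qquad z|_{v=\e}\le-M+C\eh A^2,\label{out2}\\
\|Y\|_T+\|\partial_v\log\Omega\|_T\le C.\label{out3}
\end{gather}
\end{theorem}

\section{The Preliminary Estimates}

\subsection{The Bootstrap}
On a region $\tau_\infty\le\tau\le\tau_*\le\Lambda$, where $\tau_\infty=1/|u_\infty|$, define
\begin{align*}
\mathcal O&=\|\gamma-\mathring\gamma,\log\Omega,b\|_{\infty,4}+\|\psi\|_\infty+\|h,\hb\|_{H,4}+\|\Yb,w,w^\dagger\|_{\Hb,4}+\|P\|_H+\|\Bb\|_{\Hb},\\
\mathcal R&=\|\Yh\|_T+\|\Yh\|_{H,4}+\|B\|_H+\|z\|_{\infty,4}.
\end{align*}
We assume
\begin{equation}\label{BA}
\mathcal O\le\e^{1/4},\qquad\mathcal R\le R_0 .
\end{equation}
Until the end of Section \ref{estimates}, the constant in $\ls$ depends only on $\Lambda$, while $C_*$ may also depend on $R_0$. We take $\e$ small depending on both. By \eqref{BA}, multiplication by $\cc$ costs at most $C_*$ in the norms with $k=3$, and
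\begin{equation}\label{Phi}
\|\Phi\|_H+\|Y\|_{H,4}+\|Y\|_T\le C_*,\qquad\|\Phib\|_{\Hb}\ls\mathcal O .
\end{equation}
We write $\phi_0$ for the value of $\phi$ at $\tau=\tau_\infty$, extended to be independent of $\tau$.

\subsection{Initial Data}
\begin{lemma}\label{data}
On $\tau=\tau_\infty$,
\begin{gather*}
\|\Yh\|_{H,6}+\|z\|_{\infty,6}+\|B\|_{H,5}+\|P\|_{\infty,4}\ls1,\\
\|\gamma-\mathring\gamma\|_{\infty,6}+\|h,\hb\|_{\infty,5}+\|\Yb,w,w^\dagger,b\|_{\infty,4}\ls\eh .
\end{gather*}
\end{lemma}
\begin{proof}
Here $\Omega=1$ and $\hb=-\tau h$. We solve ordinary differential equations in $v$, with values in $H^k(\BB_p)$, in the following order.

The equation $\partial_vz=-|f|^2-\frac12(2\kappa+\tau z)^2$ bounds $z$. The transported $\gamma$-orthonormal frame obeys $\partial_ve_A=-\tau Y_{AB}e_B$, where $Y_{AB}$ is $O(\eh A(p))$ in $L^1_vH^6(\BB_p)$. This bounds $\gamma$ and $\Yh$. Eliminating $B$ gives $D_4h=\dv\Yh-\frac12\nabla\tr Y+\tau Y*h$. This bounds $h$, and then \eqref{constr} bounds $B$.

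By \eqref{four} and \eqref{ren}, the pair $(y,P)$ now solves a linear system whose coefficients and sources are bounded in $L^1_vH^4$. So $\|y,P\|_{\infty,4}\ls1$. Finally, the equations for $y,\Ybh,w,w^\dagger,b$, taken in this order, have sources bounded in $L^2_vH^4$. Integration gains $\eh$.
\end{proof}

\subsection{Transport, Elliptic and Energy Estimates}
\begin{lemma}\label{linear}
Under \eqref{BA} the following hold.
\begin{enumerate}
\item[(a)] If $\phi|_{v=0}=0$, then $\|\phi\|_\infty\ls\|D_4\phi\|_{L^\infty_\tau L^1_v}\le\eh\|D_4\phi\|_H$ and $\|\phi\|_{\Hb}\ls\eh\|D_4\phi\|_D$.
\item[(b)] $\|\phi\|_T\ls\|\phi_0\|_H+\|D_3\phi\|_D$. For scalars, also $\|\phi\|_{\infty,4}\ls\|\phi_0\|_{\infty,4}+\|D_3\phi\|_{L^\infty_vL^1_\tau,4}$.
\item[(c)] Let $\mathcal D$ be $(\dv,\curl)$ on $1$-forms, $\dv$ on trace-free symmetric tensors, or $(w,w^\dagger)\mapsto\nabla w+{}^*\nabla w^\dagger$. Then $\|\phi\|_{X,4}\ls\|\mathcal D\phi\|_X+\|\phi\|_X$.
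\item[(d)] Let $(\phi,\phi',F,F')$ be $(B,P,F_1,F_2)$ or $(P,\Bb,F_3,F_4)$. Then
\[
\|\phi\|_H+\|\phi'\|_{\Hb}\ls\|\phi_0\|_H+\|F\|_D+\|F'\|_I .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Work in normal coordinates on $\BB(p,2)$, with a cutoff $\zeta$ equal to $1$ on $\BB_p$. This larger ball is covered by boundedly many unit balls, on which $A$ is comparable to $A(p)$.

Part (a) follows from \eqref{coord} and Gr\"onwall's inequality, since $\int\|Y\|_{H^3(\BB_p)}dv\le C_*\eh\le1$.

For (b), differentiate the equation for $\zeta\phi$ and integrate the term $b\cdot\partial$ by parts. For $k=3$, and for $k=4$ if $\phi$ is a scalar, this gives
\[
\partial_\tau\|\zeta\phi\|_{H^k}\ls\|D_3\phi\|_{H^k(\BB(p,2))}+\mathcal O\,\|\phi\|_{H^k(\BB(p,2))}.
\]
Integrate in $\tau$, take the norm in $v$ and the weighted supremum in $p$, and absorb the last term.

Part (c) is the interior elliptic estimate. It is uniform because $\gamma$ is close to $\mathring\gamma$ in $H^4$.

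For (d), apply $\partial^i$, $|i|\le3$, to both equations. Contract the second with $\zeta^2\partial^i\phi'$. Contract the first with $\zeta^2\Omega^{-2}\partial^i\phi$ in the case \eqref{pair1}, and with $\zeta^2\Omega^{2}\partial^i\phi$ in the case \eqref{pair2}. Add and integrate with the area form of $\gamma$. The principal angular terms cancel after an integration by parts, and $\partial_v\Omega$ does not appear. With $\mathcal X=\|\phi\|_H+\|\phi'\|_{\Hb}$ we obtain
\[
\mathcal X^2\ls\|\phi_0\|_H^2+\mathcal X(\|F\|_D+\|F'\|_I)+\mathcal O\|\phi\|_D^2+\eh\|Y\|_T\|\phi'\|_{\Hb}^2+\|\phi\|_D\|\phi'\|_D .
\]
The last term collects the commutators with the angular operators and the angular derivatives of $\zeta$ and $\Omega$. It is $\ls\eh\mathcal X^2$ by \eqref{holder}. So the last three terms are absorbed.
\end{proof}

\section{Estimates for Ricci Coefficients and Curvature}\label{estimates}

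\begin{proposition}\label{small}
Under \eqref{BA}, $\mathcal O\le C_*\eh$.
\end{proposition}
\begin{proof}
We use Lemma \ref{data} for all initial values.

\emph{Step 1.} By \eqref{Phi}, $\partial_v\gamma$ and $\partial_vb$ are bounded by $C_*$ in $\|\cdot\|_{H,4}$. The $D_4$ derivatives of $h,\Yb,w,w^\dagger$ have the form $\cc\,\Phi$. By \eqref{mass}, $\|D_4m\|_{L^\infty_\tau L^1_v}\le C_*$. Integration in $v$ and Lemma \ref{linear}(a) give $\|m\|_\infty\le C_*$ and
\[
\|\gamma-\mathring\gamma,b\|_{\infty,4}+\|h,\Yb,w,w^\dagger\|_\infty+\|m\|_H\le C_*\eh .
\]

\emph{Step 2.} By \eqref{F} and \eqref{holder}, $\|F_3\|_D\le C_*\mathcal O^2\le C_*\eh$ and $\|F_4\|_D+\|D_4J\|_D\le C_*$. Lemma \ref{linear}(d) and (a) give
\[
\|P\|_H+\|\Bb\|_{\Hb}+\|J\|_{\Hb}\le C_*\eh .
\]

\emph{Step 3.} We have $(\dv h,\curl h)=(m-P_1,P_2)$ and $\nabla w+{}^*\nabla w^\dagger=J+\Bb$. So Lemma \ref{linear}(c) gives $\|h\|_{H,4}+\|w,w^\dagger\|_{\Hb,4}\le C_*\eh$.

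\emph{Step 4.} By \eqref{three}, \eqref{mass} and Lemma \ref{linear}(b),
\[
\|\log\Omega,y\|_{\infty,4}+\|\mb\|_T\ls\eh+\|w\|_{\Hb,4}+\|P\|_H+\|h\|_{H,4}+C_*\mathcal O^2\le C_*\eh .
\]

\emph{Step 5.} The last identity in \eqref{constr} gives $\|\hb\|_\infty\le C_*\eh$. Apply Lemma \ref{linear}(c) to $(\dv\hb,\curl\hb)=(\mb-\tau P_1,-\tau P_2)$ and to the equation for $\dv\Ybh$. This gives $\|\hb\|_{H,4}+\|\Yb\|_{\Hb,4}\le C_*\eh$. Every term of $\mathcal O$ has now been estimated.
\end{proof}

\begin{proposition}\label{large}
Under \eqref{BA}, $\|\Yh-\Yh_0\|_T\le C_*\eh$ and $\mathcal R\ls1$.
\end{proposition}
\begin{proof}
By \eqref{coord}, \eqref{three} and Proposition \ref{small}, $\|D_3(\Yh-\Yh_0)\|_D\le C_*\eh$. Lemma \ref{linear}(b) gives the first claim, and hence $\|\Yh\|_T\ls1$. By \eqref{F} and \eqref{holder},
\[
\|F_1\|_D\le C_*\eh,\qquad\|F_2\|_I\ls\|\Yh\|_T^2+C_*\eh\ls1 .
\]
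So $\|B\|_H\ls1$ by Lemma \ref{linear}(d). Since $\|\tr Y\|_{H,4}\le C_*\eh$, the equation for $\dv\Yh$ gives $\|Y\|_{H,4}\ls1$. Finally, $\|z\|_{\infty,4}\ls\|Y\|_{H,4}^2\ls1$ by \eqref{four}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Choose $R_0$ large in terms of $\Lambda$, and then $\e_0$ small. By Lemma \ref{data}, \eqref{BA} holds for $\tau_*$ near $\tau_\infty$, and the two propositions improve it.

The continuation argument is the usual one, as in \cite{AL,LR}. With more angular derivatives the same estimates are linear in their top order terms, and they close on sufficiently small rectangles in $(\tau,v)$. Derivatives in $\tau$ and $v$ are then recovered from the equations. So the solution is smooth up to $\tau_*$, and local existence extends it until $\tau_*=\Lambda$.

Sobolev's inequality and \eqref{four}, \eqref{three} give \eqref{out1}, except for $\partial_\tau b$. For that term, differentiate $\partial_vb=4\Omega^2(\hb-\nabla\log\Omega)^\sharp$ in $\tau$ and use \eqref{three}. The resulting terms are $O(\eh A)$, because $w,\Yb$ are so in $C^1$ and $\tau\Bb$ is so by \eqref{constr}.

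The bounds \eqref{out2} follow from $z=-\int\Omega^{-2}|Y|^2dv$, Proposition \ref{large} and $|\Yh_0|_{\gamma_0}=|f|$. For \eqref{out3}, apply Lemma \ref{linear}(b) to
$D_3\partial_v\log\Omega=\tau\partial_vw-\partial_vb\cdot\partial\log\Omega$.
\end{proof}

\section{Formation of Trapped Surfaces}\label{formation}

\begin{theorem}\label{form}
Given $\alpha\in(0,1]$ and $\Lambda_0\ge1$, there is $\e_1>0$ with the following property. Let $\lambda\ge1$, $|u_\infty|\ge1$, $\e\le\e_1$ and $d_0\ge1$. Let $G\subset\BB(q_0,d_0)$ be closed, let $G'$ be its $\frac34$-neighborhood, and put $\nu=1_{G'}\sum_{i\le6}\int_0^\e|\no^if|^2dv$. Suppose that
\begin{equation}\label{frost}
\int_GM\ge1,\qquad\int_{\BB(x,d)}\nu\le\Lambda_0(d/d_0)^\alpha\quad\text{for all }x\in S,\ d\ge1 .
\end{equation}
Then the maximal development contains a smooth embedded trapped sphere.
\end{theorem}

In this section constants depend only on $\alpha$ and $\Lambda_0$. For $j=0,1,2$ choose a cutoff $0\le\zeta_j\le1$ with bounded derivatives, equal to $1$ within distance $j/4$ of $G$ and supported within distance $j/4+1/8$. We first replace $f$ by $\zeta_2f$, and undo this at the end.

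Let $|x-x'|$ be the chordal distance on $S$, and put
\[
\mathsf k(x,x')=(1+|x-x'|^2)^{-2},\qquad\nu_1=\mathsf k*\nu,\qquad A^2=\kappa+\nu_1 .
\]
Then $\int_SA^2\ls1$, and $A$ satisfies the hypotheses of Theorem \ref{exist} for every large enough $\Lambda$. By Sobolev's inequality, $M+|\no M|+|\no\nu_1|\ls\nu_1$. The trapped sphere will be a graph
\[
\Sigma=\{u=-R(x),\ v=V(x)\}.
\]

\subsection{The Function $R$}
\begin{lemma}\label{radius}
There are $c_0\gtrsim1$ and a smooth $R=e^\phi\le\frac12$ with $|\no\phi|\ls1$ and $|\no^2\phi|\ls A+|\no\phi|^2$ such that
\[
\kappa-\lo\phi-\frac{\zeta_0M}{2R}\le-A^2-c_0\,1_{G'}|\no\phi|^2\ \text{ on }S,\qquad R\ge c_0\ \text{ on }G'.
\]
\end{lemma}
\begin{proof}
Let $c_1=2\int A^2/\int\zeta_0M\ls1$ and $\mathfrak s=2\nu_1-c_1\zeta_0M$. Then $\int\mathfrak s=-8\pi$ and $|\mathfrak s|+|\no\mathfrak s|\ls\nu_1$. Put
\[
\varphi_0(x)=\frac1{2\pi}\int_S\log\frac{|x-x'|}{d_0}\,\mathfrak s(x')\,dx' .
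\]
Since $\frac1{2\pi}\lo\log|x-x'|$ is the Dirac mass at $x'$ minus $\kappa/4\pi$, we have $\lo\varphi_0=2A^2-c_1\zeta_0M$.

Split the integral smoothly at $|x-x'|\approx1$. This gives $|\no\varphi_0|\ls1$. By the Cauchy--Schwarz inequality and $\mathsf k*\mathsf k\ls\mathsf k$, it also gives
\[
|\no^2\varphi_0|\ls\nu_1+\mathsf k^{1/2}*\nu_1\ls\nu_1+(\mathsf k*\nu_1)^{1/2}\ls A .
\]

The function $\nu_1$ is a superposition of rotated copies of $\nu$, and it varies by a bounded factor on unit balls. So $\int_{\BB(x,d)}\nu_1\ls(d/d_0)^\alpha$ for all $d>0$. Put $L(x)=\log(1+|x-q_0|/d_0)$. The decay of $\mathsf k$ gives $\int L\nu_1\ls1$. Moreover,
\[
\Big|\log\frac{|x-x'|}{d_0}-L(x)\Big|\le\log^+\frac{d_0}{|x-x'|}+\log2+L(x').
\]
The right side has bounded integral against $\nu_1(x')$. Hence $\varphi_0=-4L+O(1)$, and $\varphi=\varphi_0-\max\varphi_0$ is bounded below on $G'$.

Let $\phi=\varphi+e^\varphi+\text{const}$, with the constant chosen so that $\max R=\min(\frac12,\frac1{4c_1})$. Since $0<e^\varphi\le1$,
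\[
\lo\phi=(1+e^\varphi)\lo\varphi+e^\varphi|\no\varphi|^2\ge2A^2-2c_1\zeta_0M+e^\varphi|\no\varphi|^2 .
\]
The lemma follows, because $2c_1\le1/(2R)$, $\kappa\le A^2$ and $|\no\varphi|\le|\no\phi|\le2|\no\varphi|$.
\end{proof}

We now apply Theorem \ref{exist} with $\Lambda\ge2/c_0$.

\subsection{The Function $V$}
The surface must pass from $v=\e$ to $v=0$ through a region where $Y$ has no pointwise bound. We make $V$ concave enough to dominate $Y$.

Since $\int A^2\ls1$, we may sum the square of \eqref{out3} over a covering by unit balls. This shows that $\sup_{\tau,x}(|Y|+|\partial_v\Omega|)$ is bounded in $L^2_v$. Given a large constant $C_1$, choose a smooth function $\Gamma(v)$ with
\[
\Gamma\ge C_1\big(1+\sup_{\tau,x}(|Y|+|\partial_v\Omega|)\big),\qquad\int_0^\e\Gamma\,dv\ls C_1\eh .
\]
Solve $\mathcal F''=\Gamma\mathcal F'$ with $\mathcal F(0)=0$ and $\mathcal F'(0)=1$. For small $\e$ we have $1\le\mathcal F'\le2$. Define $V$ by $\mathcal F(V)=\mathcal F(\e)\zeta_1$. Then $V=\e$ on the support of $\zeta_0$, $V=0$ off the support of $\zeta_1$, and
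\begin{equation}\label{V}
|\no V|\ls\e,\qquad\no^2V=-\Gamma(V)\,dV\otimes dV+O(\e).
\end{equation}

\subsection{The Null Expansions}
\begin{lemma}\label{expan}
Let $C_1$ be large and $\e$ small. For suitably normalized future null normals, the expansions $\theta,\underline\theta$ of $\Sigma$ over $G'$ satisfy $\underline\theta<0$ and
\[
R\theta\le\kappa-\lo\phi+\frac z{2R}+C\eh\big(A^2+|\no\phi|^2\big).
\]
Off the support of $\zeta_1$, $R\theta=\kappa-\lo\phi$ and $R\underline\theta=-1$.
\end{lemma}
\begin{proof}
By \eqref{out1} and \eqref{V}, $\Sigma$ is spacelike. For constants $\xi_1,\xi_2$ put $W=-\xi_1R+\xi_2V$ and $\Psi=\xi_1u+\xi_2v-W$. The function $\Psi$ vanishes on $\Sigma$. We have $\Lb\Psi=\xi_1-\tau^2b\cdot\partial W$ and
\[
n:=-\operatorname{grad}\Psi=\frac{(\Lb\Psi)\partial_v+\xi_2\Lb}{2\Omega^2}+\tau^2\nabla W,\qquad Q:=g(n,n)=-\Omega^{-2}\xi_2\Lb\Psi+\tau^2|\nabla W|^2 .
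\]
Fix a point of $\Sigma$ and choose $\xi_1,\xi_2$ so that $Q=0$ there. Let $n'$ be the other null normal, with $g(n,n')=-1$. The expansion along $n$ is $-\tr_\Sigma\operatorname{Hess}\Psi=-\Box_g\Psi+n'(Q)$. Computing the divergence of $n$ with \eqref{four} and \eqref{three}, we find that it equals
\begin{equation}\label{theta}
\tfrac12(2\kappa\tau+\tau^2z)\Lb\Psi+\frac{\xi_2}{2\Omega^2}(\tau^2y-2\tau)+\tau^2(\Delta W+2\tau h\cdot\nabla W)+n'(Q).
\end{equation}

Over $G'$ we have $\tau=1/R\approx1$. There the equation $Q=0$ has the outgoing solution $(\xi_1,\xi_2)=(1,\xi)$ with $\xi=(1+O(\eh))|\no\phi|^2$. It also has the incoming solution $(\underline\xi,1)$ with $|\underline\xi|\ls\eh|\nabla V|$. For the latter, $|\nabla W|\ls|\nabla V|$ and $\Lb\Psi=O(|\nabla V|^2)$. Put $\mathcal G=\Gamma(V)|\nabla V|^2$, so that $\Delta V=-\mathcal G+O(\e)$.

\emph{The outgoing expansion.} By the description of the incoming solution,
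\[
n'=(1+O(\eh))\partial_u+O(|\nabla V|^2)\partial_v+O(\eh)\partial_x .
\]
By \eqref{out1}, \eqref{V} and Lemma \ref{radius},
\[
\partial_uQ=(2+O(\eh))R^{-1}|\no\phi|^2,\qquad|\partial_vQ|\ls\xi\,\Gamma/C_1,\qquad|\partial_xQ|\ls A^2+|\no\phi|^2+\xi\mathcal G .
\]
Up to $O(\eh)(A^2+|\no\phi|^2)$, the first three terms of \eqref{theta} are
\[
\frac\kappa R+\frac z{2R^2},\qquad-\frac{|\no\phi|^2}R,\qquad-\frac{\lo\phi+|\no\phi|^2}R-\frac{\xi\mathcal G}{R^2}.
\]
The leading terms in $|\no\phi|^2$ cancel against $\partial_uQ$. The terms containing $\mathcal G$ add up to at most $-\xi\mathcal G(R^{-2}-C\eh-C/C_1)\le0$. This proves the bound for $\theta$.

\emph{The incoming expansion.} Now $n'$ has bounded components, and every first derivative of $Q$ is $O(\e+(\eh+C_1^{-1})\mathcal G)$. So \eqref{theta} is at most
\[
-R^{-1}+C\eh-\mathcal G(R^{-2}-C\eh-C/C_1)<0 .
\]

Off the support of $\zeta_1$ the surface lies in $\Hb_0$, and the same computation has no error terms.
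\end{proof}

\begin{proof}[Proof of Theorem \ref{form}]
By \eqref{out2}, $z\le-\zeta_0M+C\eh A^2$ on $\Sigma$. Lemmas \ref{radius} and \ref{expan} therefore give $\theta<0$ and $\underline\theta<0$ everywhere if $\e$ is small.

It remains to return to the original data. Along a causal curve, $|dx-b\,d\tau|_\gamma^2\le4\Omega^2d\tau\,dv$, so the total angular displacement is $O(\eh)$. Hence the causal past of the closure of $\Sigma\cap\{v>0\}$ meets $H_{u_\infty}$ only over the interior of $\{\zeta_2=1\}$. There the two sets of data agree. By uniqueness in domains of dependence, this part of $\Sigma$ lies in the development of the original data. The rest of $\Sigma$ lies on $\Hb_0$, and its expansions depend only on the data there. Finally, being trapped is an open condition, so by local existence near $\Hb_0$ we may push $\Sigma$ into $0<v<\e$.
\end{proof}

\section{A Scaling Argument and the Choice of the Cap}\label{scaling}

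\subsection{A Spacetime Rescaling}
Given data over the unit sphere and constants $\lambda\ge1$, $E>0$, put
\[
g'=(\lambda/E)^2g,\qquad u'=u/E,\qquad v=\lambda^2\ub/E .
\]
The metric $g'$ is vacuum and has the same lapse $\Omega$. Its data are those of Section \ref{setting} over the sphere of radius $\lambda$. In orthonormal components,
\begin{equation}\label{scale}
f'=\lambda^{-2}f,\qquad\int|\no'^if'|^2dv\;d\mathrm{Area}'=\frac{\lambda^{-2i}}E\int|\no^if|^2d\ub\;d\mathrm{Area}.
\end{equation}

\subsection{The Stopping Time}
Write $\DD=\DD(p,\varrho)$ and $2\DD=\DD(p,2\varrho)$, where $\varrho\le1$.

\begin{lemma}\label{poin}
For $q\in\DD$, $r\le\varrho$ and every tensor $\phi$ of a fixed rank,
\[
r^2\sup_{\DD(q,r)}|\phi|^2+\sum_{i\le N}r^{2i}\int_{\DD(q,r)}|\no^i\phi|^2\ls_N\int_{\DD(q,r)\cap\DD}|\phi|^2+r^{2N}\int_{\DD(q,r)}|\no^N\phi|^2 .
\]
\end{lemma}
\begin{proof}
The set $\DD(q,r)\cap\DD$ contains a cap of radius $r/2$. Rescale to $r=1$; the curvature then lies in $[0,1]$. If the bound for the sum failed, Rellich's theorem would give a nonzero limit with $\no^N\phi=0$ that vanishes on a ball. This is impossible, since its components in a parallel frame are polynomials along geodesics. The supremum is bounded by Sobolev's inequality.
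\end{proof}

The next statement covers both kinds of upper bound in the introduction.

\begin{theorem}\label{general}
Let $0<\alpha\le1$, $0<r_*\le\varrho\le1$ and $\Theta(r)=r_*^{-2}(r/r_*)^\alpha$. Suppose that
\begin{equation}\label{morrey}
\int_0^\delta\int_{\DD(q,r)\cap2\DD}|\no^Nf|^2\le\pi\delta\,\Theta(r)^{N+1}\quad\text{for all }q\in\mathbb S^2,\ r\ge r_* .
\end{equation}
If $\int_\DD M$ and $|u_\infty|$ are at least $K\delta\Theta(\varrho)$, where $K=K(N,\alpha)$, then the maximal development contains a trapped sphere.
\end{theorem}
\begin{proof}
For $t\le\delta$ let $\mathfrak m_t$ be the measure with density $1_\DD\int_0^t|f|^2d\ub$. The function
\[
t\mapsto\max\Big\{\frac{\mathfrak m_t(\DD(q,r))}{\delta\Theta(r)}:\ q\in\DD,\ r_*\le r\le\varrho\Big\}
\]
is continuous, vanishes at $0$, and is at least $K$ at $\delta$. Fix $t$ where it equals $K$, and let $(q_0,r_0)$ attain the maximum. Discard the data with $\ub>t$, and put
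\[
G=\DD\cap\DD(q_0,r_0),\qquad\lambda^2=\Theta(r_0)\ge r_*^{-2},\qquad E=\mathfrak m_t(G)=K\delta\lambda^2 .
\]
Let $\mathfrak n$ be the measure with density $\lambda^{-2N}1_{2\DD}\int_0^t|\no^Nf|^2d\ub$. We claim that
\begin{equation}\label{claim}
(\mathfrak m_t+\mathfrak n)(\DD(q,r))\ls_NK\delta\Theta(r)=E(r/r_0)^\alpha\quad\text{for all }q\in\mathbb S^2,\ \lambda^{-1}\le r\le r_0 .
\end{equation}

Suppose first that $r\ge r_*$. For $\mathfrak m_t$, cover $\DD\cap\DD(q,r)$ by boundedly many caps of radius $r$ centered in $\DD$. For $\mathfrak n$, use \eqref{morrey} and $\Theta(r)\le\lambda^2$.

Now let $r<r_*$. Lemma \ref{poin} at scale $r_*$, integrated in $\ub$, bounds the density of $\mathfrak m_t$ by $CK\delta r_*^{-4}$. So $\mathfrak m_t(\DD(q,r))\ls K\delta r_*^{-2}(r/r_*)^2$. Also
\[
\mathfrak n(\DD(q,r))\le\pi\delta r_*^{-2}(\lambda r_*)^{-2N}\le\pi\delta r_*^{-2}(r/r_*)^{2N}.
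\]
Both bounds are $\ls K\delta\Theta(r)$, which proves \eqref{claim}.

Rescale with these $\lambda$ and $E$, and put $d_0=\lambda r_0\ge1$. Then $\int_GM'=1$, $|u'_\infty|\ge1$ and $\e=\lambda^2t/E\le1/K$. The caps of radius $1/\lambda$ about a $\frac1{4\lambda}$-net of $G$ lie in $2\DD$, have bounded overlap, and cover $G'$. Apply Lemma \ref{poin} to each of them. By \eqref{scale} and \eqref{claim}, the second condition in \eqref{frost} holds for $1\le d\le d_0$, and hence for all $d\geq1$, with $\Lambda_0$ depending only on $N$. In particular $\Lambda_0$ does not depend on $K$. So Theorem \ref{form} applies once $K\ge\max(1,1/\e_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $r_*=a^{-1/(2N+4)}$ and $\alpha=2/(N+1)$. Then $\Theta(r)^{N+1}=ar^2$. So \eqref{upper} implies \eqref{morrey}, and $\delta\Theta(\varrho)=E_\varrho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
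Some cap of radius $1$ carries a fixed fraction of $\int_{\mathbb S^2}M$, which gives (a). For (b), let $p$ be a maximum point of $M$ and $\varrho=a^{-1/(2N+4)}$. Lemma \ref{poin} gives $\varrho^2M(p)\ls\int_\DD M+E_\varrho$, and $\varrho^{-2}E_\varrho=\delta a^{2/(N+2)}$. So \eqref{lower} holds. Theorem \ref{sharp} with these two values of $\varrho$ gives the counterexamples; note that $\DD(p,4)=\mathbb S^2$.

For the last statement, use Theorem \ref{general} with $\varrho=1$, $r_*=a^{-1/(2N+2)}$ and small $\alpha$. Then $\Theta(r_*)^{N+1}=a$ and $\Theta(1)=a^{(1+\alpha/2)/(N+1)}$.
\end{proof}

\section{Optimality of the Criterion}\label{optimal}

We prove Theorem \ref{sharp}. The notation of Sections \ref{setting}--\ref{scaling} is no longer in force. By scaling, $\delta=1$. Let $\vartheta$ be the distance from $p$ on the unit sphere, and put
\[
s=|u|,\qquad\ell=(a\varrho^2)^{\frac1{2N+2}}\ge\varrho^{-1},\qquad\amp=\e\ell/\varrho,\qquad s_0=C_0\varrho^{-2}.
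\]
We first choose $C_0$ large and then $\e$ small, both independently of $a,\varrho,u_\infty$. Since $E_\varrho=\ell^2$, we may assume $|u_\infty|\ge200C_0\ell^2\varrho^{-2}$.

\subsection{The Data}
We view $f$ as a function of spin weight $2$. On functions of spin weight $j$, let $\mathcal C=-\lo+j^2$ be the Casimir operator of the rotation group.

Cover $\DD(p,4\varrho)$ by boundedly many caps $\DD(p_i,\varrho/2)$ centered in it. For each $i$ choose a cutoff $\zeta_i$ at scale $\varrho$, equal to $1$ on that cap and supported in $\DD(p_i,\varrho)$. Let $x_i$ be a normal coordinate at $p_i$, and $\mathbf e_i$ a radially parallel unit section. Let $g_i\in C_c^\infty(0,1)$ be orthonormal in $L^2$. Put
\[
f=(\ell^{-2}\mathcal C)^2f^0,\qquad f^0=\amp\sum_ig_i(v)\,\zeta_i\,e^{\sqrt{-1}\,L\ell x_i}\,\mathbf e_i,
\]
where $v=\ub$ on $H_{u_\infty}$ and $L$ is a large absolute constant. On $\DD(p_i,\varrho/2)$ the coefficient of $g_i$ in $f$ has modulus at least $(cL^4-CL^3)\amp\ge\amp$. Hence
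\[
M\gtrsim\amp^2=\e^2\varrho^{-2}E_\varrho\ \text{ on }\DD(p,4\varrho),\qquad|\partial_v^j\no^i(f,f^0)|\ls_{i,j}\amp\ell^i .
\]
Since $\amp\ell^N=\e a^{1/2}$, the bounds in Theorem \ref{sharp} hold for small $\e=\e(N)$.

Extend $f$ by zero to $v\le3$ and attach the Minkowskian region $v\le0$. Let $g_0$ be the Minkowski metric, with area radius $r=v-u$. Let $\mathcal J$ be the $g_0$-causal future of $\{u=u_\infty,\ v\ge0,\ \vartheta\le5\varrho\}$. On a $g_0$-causal curve, $r^2|d\vartheta|^2\le4\,du\,dv$. So in $\{0\le v\le3,\ u<0\}$ a causal curve ending at radius $s$ has angular displacement at most $4s^{-1/2}$. In particular,
\begin{equation}\label{support}
\vartheta\le5\varrho+4s^{-1/2}\quad\text{on }\mathcal J\cap\{v\le3,\ u<0\}.
\end{equation}
Outside $\mathcal J$ the solution equals $g_0$.

\subsection{Equations}
Incoming null hypersurfaces can form caustics for these data, so we use only outgoing ones. Let $v$ be the affine parameter along the generators of $H_u$, normalized on $\Hb_0$ as in Minkowski space. Transport the Minkowskian null tetrad in parallel along these generators. This is the gauge of Newman and Unti \cite{NU}. In the rest of this section, $D,\Delta,\delta$, the spin coefficients and the Weyl components $\Psi_0,\dots,\Psi_4$ have their meaning from \cite{NP}. Thus
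\[
D=\partial_v,\qquad\Delta=\tfrac12\partial_u+U\partial_v+X\cdot\no,\qquad\delta=\omega\partial_v+\xi\cdot\no .
\]
We use the round connection $\no$ on spin-weighted functions and subtract it from $\alpha,\beta,\gamma$. This leaves the form of the equations unchanged. They read $\tau=\bar\alpha+\beta$ and
\begin{equation}\label{radial}
\begin{aligned}
D\xi&=\rho\xi+\sigma\bar\xi,&D\omega&=\rho\omega+\sigma\bar\omega-\tau,&DX&=\bar\tau\xi+\tau\bar\xi,\\
DU&=\bar\tau\omega+\tau\bar\omega-\gamma-\bar\gamma,&D\rho&=\rho^2+|\sigma|^2,&D\sigma&=2\rho\sigma+\Psi_0,\\
D\alpha&=\rho\alpha+\bar\sigma\beta,&D\beta&=\rho\beta+\sigma\alpha+\Psi_1,&D\gamma&=\tau\alpha+\bar\tau\beta+\Psi_2,\\
D\lambda&=\rho\lambda+\bar\sigma\mu,&D\mu&=\rho\mu+\sigma\lambda+\Psi_2,&D\nu&=\tau\lambda+\bar\tau\mu+\Psi_3,
\end{aligned}
\end{equation}
together with the Bianchi equations, for $0\le j\le3$,
\begin{equation}\label{bianchi}
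\begin{aligned}
\Delta\Psi_j-\delta\Psi_{j+1}={}&j\nu\Psi_{j-1}+\big((4-2j)\gamma-(j+1)\mu\big)\Psi_j\\
&+\big((2j-2)\beta-(4-j)\tau\big)\Psi_{j+1}+(3-j)\sigma\Psi_{j+2},\\
D\Psi_{j+1}-\bar\delta\Psi_j={}&(4-j)\rho\Psi_{j+1}+(2j-4)\alpha\Psi_j-j\lambda\Psi_{j-1}.
\end{aligned}
\end{equation}
In Minkowski space $\rho=2\mu=-1/r$ and $\xi=m/r$, where $m$ is a unit complex null vector of $\mathbb S^2$, and all other quantities vanish.

Assign the weights
\[
\begin{array}{c|c|c|c|c}
\rho,\sigma&\omega,\tau,\alpha,\beta&\xi,U,\gamma,\lambda,\mu&X,\nu&\Psi_j\\\hline
0&1/2&1&3/2&j/2
\end{array}
\]
For the connection and the curvature these are the signatures for decay rates of \cite{An}. The equations are homogeneous if $D,\delta,\Delta$ have weights $0,\frac12,1$. Let $\Gamma$ collect the differences between the quantities in the first four columns and their Minkowskian values, each multiplied by $s^{\text{weight}}$. Put
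\[
\Phi_j=s^{1+j/2}\Psi_j,\qquad t=-2\log s,\qquad Z=s^{-1/2}\no .
\]
Let $\cc$ denote coefficients that are bounded together with their $\partial_t,\partial_v,Z$ derivatives. Then \eqref{radial} becomes
\begin{equation}\label{Gam}
\partial_v\Gamma=\cc\,\Gamma+\cc\,\Gamma\Gamma+s^{-1}\cc\,(\Phi_0,\dots,\Phi_3),\qquad\Gamma|_{v=0}=0 .
\end{equation}
The system \eqref{bianchi} becomes $\mathcal L_\Gamma\Phi=0$, where $\mathcal L_\Gamma=\mathcal L_0+\Gamma\cdot(1,\partial_v,Z)$. Up to terms $s^{-1}\cc\,(1,Z)\Phi$, the components of $\mathcal L_0\Phi$ are
\begin{equation}\label{model}
(\partial_t-\tfrac j4)\Phi_j-Z_m\Phi_{j+1},\qquad\partial_v\Phi_{j+1}-Z_{\bar m}\Phi_j\qquad(0\le j\le3).
\end{equation}

\subsection{An Energy Estimate without Growth}
We work on $\{s\ge s_0,\ 0\le v\le V(t)\}$, where $2\le V\le3$, and let $t_\infty$ correspond to $u_\infty$. At fixed $t$, let $\|\cdot\|_k$ and $|\cdot|_k$ be the $L^2([0,V]\times\mathbb S^2)$ and $L^\infty$ norms of up to $k$ derivatives $\partial_v,Z$. Sobolev's inequality on caps of radius $s^{-1/2}$ gives
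\begin{equation}\label{sob}
|\phi|_{k-2}\ls s^{1/2}\|\phi\|_k,\qquad\|\phi\phi'\|_k\ls s^{1/2}\|\phi\|_k\|\phi'\|_k\qquad(k\ge4).
\end{equation}
Write $\mathcal E_k[\Phi]=\sum_{j\le3}\|\Phi_j\|_k$.

\begin{lemma}\label{nogrowth}
Fix $k\ge4$. Suppose that $\Gamma=\Gamma_1+\Gamma_2$ with $|\Gamma_1|_k+s^{1/2}\|\Gamma_2\|_k\le e(t)$. Suppose that $e$ and $1/C_0$ are small depending on $k$, that $\int e\,dt\le1$, and that $V'\le-Ce$ for a large constant $C$. If $\Phi$ is smooth, vanishes for $v\le0$ and solves $\mathcal L_\Gamma\Phi=F$, then
\[
\mathcal E_k[\Phi](t)\ls_k\mathcal E_k[\Phi](t_\infty)+\big\|\,\|F\|_k\big\|_{(L^1\cap L^2)(t_\infty,t)} .
\]
\end{lemma}
\begin{proof}
In this proof insert the weight $e^{-\mathsf Kv}$ in all integrals. Put $\mathcal Q=\sum_{j\le3}\|\Phi_j\|_k^2$ and $\mathcal B=\sum_{j\ge1}\|\Phi_j\|_k^2$.

Apply $\partial_v^iZ^n$, $i+n\le k$, to the $j$-th pair of equations, and let $W_j=\partial_v^iZ^n\Phi_j$. Since $[\partial_t,Z]=\frac14Z$, the coefficient $\frac j4$ in \eqref{model} becomes $\frac{j+n}4$. Multiply the two equations by $\bar W_j$ and $\bar W_{j+1}$, add, and integrate the real part. The principal part of \eqref{bianchi} is symmetric. The boundary term at $v=V$ is
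\[
(-V'+O(e))|W_j|^2+|W_{j+1}|^2+O(e)|W_j||W_{j+1}|\ge0 .
\]
The commutators with $\Gamma$ are estimated by \eqref{sob}, and $[Z,Z]=O(s^{-1})$. Summing over $i,n,j$ gives
\[
\mathcal Q'+\mathsf K\mathcal B\le C_k\big(\mathcal B+\|Z\Phi_0\|_{k-1}^2\big)+C_{k,\mathsf K}\big((e+s^{-1})(\mathcal Q+\mathcal B)+\|F\|_k(\mathcal Q+\mathcal B)^{1/2}\big).
\]
The first bracket does not contain $\partial_v^i\Phi_0$, because $\frac{j+n}4=0$ for these terms.

The operator $Z_{\bar m}$ is elliptic on each sphere. So the second equation for $j=0$ gives
\[
\|Z\Phi_0\|_{k-1}^2\le C_k\mathcal B+C_{k,\mathsf K}\big((e+s^{-1})\mathcal Q+\|F\|_k^2\big).
\]
Choose $\mathsf K$ large depending on $k$. All terms in $\mathcal B$ are absorbed, which leaves
\[
\mathcal Q'\ls(e+s^{-1})\mathcal Q+\|F\|_k\mathcal Q^{1/2}+\|F\|_k^2 .
\]
Since $\int(e+s^{-1})\,dt\ls1$, Gr\"onwall's inequality finishes the proof.
\end{proof}

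\subsection{The Exterior Region}
Fix $k=30$. On $H_{u_\infty}$, $\sigma$ is a constant multiple of $f/|u_\infty|$. Let $\Phi^L$ solve the linear Bianchi system $\mathcal L_0\Phi^L=0$, vanish for $v\le0$, and have $\Psi_0=\partial_v\sigma+2\sigma/r$ on $H_{u_\infty}$. The next lemma expresses the diffraction of the pulse.

\begin{lemma}\label{diffract}
For $s\ge s_0$ and $V=3$,
\[
s^{-1}|\Phi^L|_{k+1}\ls e_L:=\frac{\amp}{\ell^2}\min\Big(\frac s{\ell^2},\frac{\ell^2}s\Big),\qquad\|\Phi^L\|_{k+1}\ls\amp\varrho .
\]
\end{lemma}
\begin{proof}
The operator $\mathcal C$ commutes with $\mathcal L_0$. So $\Phi^L=(\ell^{-2}\mathcal C)^2\Phi^0$, where $\Phi^0$ is the linear solution built from $f^0$.

Fix a point at radius $s$, and put $d=\max(s^{-1/2},\ell^{-1})$. By finite speed of propagation, we may cut $f^0$ off to a cap of radius $10d$ without changing $\Phi^0$ near this point. The initial values of $\Phi^0_1,\Phi^0_2,\Phi^0_3$ are obtained by integration in $v$, and $|u_\infty|\ge\ell^2$. So the initial energies of $(\ell^{-2}\mathcal C)^i\Phi^0$ of any fixed order are $O(\amp d)$. By Lemma \ref{nogrowth} with $\Gamma=0$, they remain so. Only finitely many orders are needed, and $\Phi_4$ is recovered from its $\partial_v$ equation.

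If $s\le\ell^2$, then \eqref{sob} gives $|\Phi^0|_{k+5}\ls s^{1/2}\amp d=\amp$. Since $\ell^{-2}\mathcal C=(s/\ell^2)(-Z\cdot Z+O(s^{-1}))$, we get the bound $\amp(s/\ell^2)^2$ for $\Phi^L$ and its derivatives at our point. If $s\ge\ell^2$, use the powers of $\ell^{-2}\mathcal C$ and Sobolev's inequality on caps of radius $1/\ell$. This gives the bound $\ell\amp d=\amp$.

This proves the first estimate. The second follows from it and \eqref{support}.
\end{proof}

\begin{proposition}\label{exterior}
The vacuum solution exists on $\{u_\infty\le u\le-s_0,\ 0\le v\le2\}$. There $\Gamma$, $s^{-1}\Phi$ and their derivatives in $\partial_t,\partial_v,Z$ up to order ten are $O(e_1)$, where
\[
e_1^2=\frac{\e^2}{\varrho^2s}\min\Big(1,\frac{\ell^2}s\Big).
\]
\end{proposition}
\begin{proof}
Write $\Phi=\Phi^L+\Phi'$ and $\mathcal E=\mathcal E_k[\Phi']$.

On $H_{u_\infty}$, \eqref{radial} and the second equation of \eqref{bianchi} determine from $\sigma$, in turn,
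\[
\rho,\qquad\Psi_0,\qquad\xi,\qquad(\omega,\alpha,\beta,\Psi_1),\qquad(\lambda,\mu,\Psi_2),\qquad\Psi_3 .
\]
Each step is algebraic or an ordinary differential equation in $v$, and involves angular derivatives only of earlier quantities. The input $\sigma$ is $O(\amp/s)$ in every norm $|\cdot|_n$. So $s^{-1}\Phi_j$, $j\le3$, differs from its linearization by $O(\amp^2/s^2)$. The difference is supported in $\vartheta\le5\varrho$, so $\mathcal E(t_\infty)\ls\amp^2\varrho/|u_\infty|$.

Make the bootstrap assumption $\mathcal E\le\e/\varrho$. Let $\Gamma_1$ solve \eqref{Gam} with $\Phi^L$ in place of $\Phi$, and put $\Gamma_2=\Gamma-\Gamma_1$. By Lemma \ref{diffract}, \eqref{sob} and Gr\"onwall's inequality in $v$,
\[
|\Gamma_1|_k\ls e_L,\qquad\|\Gamma_2\|_k\ls s^{-1}\mathcal E .
\]
So we may take $e=C(e_L+\e\varrho^{-1}s^{-1/2})$. Because $\amp/\ell^2\le\e$ and $s\ge\varrho^{-2}$, both $e$ and $\int e\,dt$ are $O(\e)$. Define $V$ by $V(t_\infty)=3$ and $V'=-Ce$. Then $V\ge2$, and the boundary $v=V(t)$ is spacelike.

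We have $\mathcal L_\Gamma\Phi'=F:=-\Gamma\cdot(1,\partial_v,Z)\Phi^L$. Since $\mathcal E\le\e/\varrho\le\amp\varrho$,
\[
\|F\|_k\ls|\Gamma_1|_k\|\Phi^L\|_{k+1}+\|\Gamma_2\|_k|\Phi^L|_{k+1}\ls e_L\amp\varrho .
\]
Lemma \ref{nogrowth} now gives
\[
\mathcal E\ls\frac{\amp^2\varrho}{\max(s,\ell^2)}=\frac{\e^2}\varrho\min\Big(1,\frac{\ell^2}s\Big),
\]
which improves the bootstrap assumption. Higher derivatives obey linear estimates for the same symmetric system. So the solution stays smooth, and local existence continues it up to $s=s_0$.

Finally, $e_L+s^{-1/2}\mathcal E\ls e_1$. The pointwise bounds follow from \eqref{sob}. We recover $\Phi_4$ and the $t$-derivatives from the equations, losing two derivatives for each $\partial_t$.
\end{proof}

\subsection{The Central Region}
Regard $(u,v)$ and the angles as coordinates on Minkowski space. Let $\varphi$ be the azimuth about $p$. The metric $g_0/s_0$ has the boosted inertial coordinates
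\[
\frac{x^0-x^3}2=\frac{u+r\sin^2\frac\vartheta2}{s_0},\qquad\frac{x^0+x^3}2=v-r\sin^2\tfrac\vartheta2,\qquad(x^1,x^2)=\frac{r\sin\vartheta}{s_0^{1/2}}(\cos\varphi,\sin\varphi).
\]
In these coordinates $\mathcal J\cap\{u\ge-200s_0,\ v\le2\}$ lies in a ball whose radius depends only on $C_0$. For $u\le-s_0$ this follows from \eqref{support}. The remaining part lies in the future of that set and in the past of the point $u=v=2$. By Proposition \ref{exterior}, $(g-g_0)/s_0$ is $O(\e)$ in $C^{10}_x$ on $\{-200s_0\le u\le-s_0,\ v\le2\}$.

We continue the solution from $\mathcal H=\{u=-2s_0,\ v\le\frac32\}$ by Cauchy stability, as follows. Multiply $g-g_0$ by a cutoff that equals $1$ on $\{-3s_0\le u\le-\frac32s_0,\ v\le\frac74\}$ and is supported in $\{-4s_0<u<-s_0,\ v<2\}$. Adding $g_0$ gives a metric $\bar g$ on $\mathbb R^{1+3}$. Let $\zeta(u/s_0)$ be a cutoff equal to $1$ for $u\le-3s_0$ and to $0$ for $u\ge-\frac52s_0$. Solve the equation $\mathrm{Ric}=\zeta\,\mathrm{Ric}(\bar g)$, reduced in the wave map gauge relative to $\bar g$, with Minkowskian data in the past.

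This is a quasilinear wave system with a source of size $O(\e)$ supported in a fixed ball. So it has a solution on any fixed slab $|x^0|\le C$ if $\e$ is small. After division by $s_0$, the solution is $O(\e)$-close to the Minkowski metric in $C^2_x$. It equals $g_0$ outside $\mathcal J$ and outside a fixed ball. By uniqueness it equals $g$ near $\mathcal H$. The gauge condition propagates, so it is vacuum in the future domain of dependence of $\mathcal H$. We use it to define $g$ for $u\ge-2s_0$.

Let $\mathcal M$ be the future domain of dependence of the whole initial cone $\{u=u_\infty,\ v\le1\}$. In the exterior region the light cones are tilted by $O(e_1)$, and $\int e_1dt\ls\e$. So $v\le\frac54$ on $\mathcal M\cap\{u\le-2s_0\}$, and $v\le1$ on $\mathcal M\setminus\mathcal J$. By the closeness to Minkowski space, the rest of $\mathcal M$ has compact closure in the slab if $C$ is large. Every point of the future boundary of $\mathcal M$ therefore lies on a null geodesic that runs back to the edge of the initial cone. So no such point can be added to a development, and $\mathcal M$ is the maximal one. It contains the maximal development of the data on $\Hb_0\cup H_{u_\infty}$.

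\subsection{Absence of Trapped Surfaces}
For small $\varrho$ the expansion of $H_u$ can be negative in the cap, so we use boosted cones as barriers. For $c\ge0$ consider the section of $\Hb_0$ given by
\[
\frac1s=a_c+c\sin^2\frac\vartheta2,\qquad a_c=\frac1{|u_\infty|}+c\varrho^2 .
\]
It is the intersection of $\Hb_0$ with the future light cone of a point $q_c$ of the flat region. The points $q_c$ form a timelike curve starting at the vertex of $H_{u_\infty}$, namely the image of a timelike ray under inversion. Let $\mathcal N_c$ be the future light cone of $q_c$ for the metric $g$, within $v\le\frac32$. We take $0\le c\le c_1$, where $a_{c_1}=1/(100s_0)$.

On these sections $s^{-1/2}\ls C_0^{-1/2}(\varrho+\vartheta)$, and their slope is
\[
Z\log s=-\Big(1-\frac s{|u_\infty|}\Big)Z\log\big(\varrho^2+\sin^2\tfrac\vartheta2\big).
\]
The right side is $O(C_0^{-1/2})$, together with its $\partial_t$ and $Z$ derivatives. By \eqref{support}, a generator can therefore meet $\mathcal J$ only if $\vartheta\le7\varrho$ and $s\ge4s_0$ along its part in $0\le v\le\frac32$. There Proposition \ref{exterior} applies. It follows that the map sending a point of $\Hb_0$ and a value of $v$ to the corresponding point of the generator is $C^1$-close to the identity, in the frame $\partial_t,\partial_v,Z$. So the cones $\mathcal N_c$ foliate the part of $\mathcal M$ between $\mathcal N_0=H_{u_\infty}$ and $\mathcal N_{c_1}$, smoothly away from their vertices. The rest of $\mathcal M$ lies in $u\ge-200s_0$.

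\begin{lemma}\label{barrier}
Each $\mathcal N_c$, $0\le c\le c_1$, has positive expansion.
\end{lemma}
\begin{proof}
This is clear on generators that miss $\mathcal J$. Consider one that meets $\mathcal J$, normalized by $\dot v=1$ on $\Hb_0$. At $\Hb_0$ its shear vanishes, and its expansion is
\[
\theta_0=\frac2s(1-\lo\log s)=2s\,a_c(a_c+c)\approx a_c+c\ls1 .
\]
Here we used that $sa_c\approx1$ for $\vartheta\le7\varrho$.

If $a_c\ge2/|u_\infty|$, then $\theta_0\gtrsim c\gtrsim\varrho^{-2}/s$. Otherwise $s\approx|u_\infty|\ge\ell^2\varrho^{-2}$ and $\theta_0\gtrsim1/s$. In both cases $e_1^2\ls\e^2\theta_0$.

Along the generator the tidal curvature is $O(s^{-1}|\Phi|)=O(e_1)$, and the affine length is bounded. So the shear is $O(e_1)$. The Raychaudhuri equation then bounds the expansion below by $C^{-1}\theta_0-Ce_1^2>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose that $\Sigma\subset\mathcal M$ is a closed trapped surface.

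Assume first that $\Sigma$ meets one of the cones $\mathcal N_c$, and take the least such $c$. The contact point is not the vertex, since a spacelike surface through $q_c$ cannot stay in its causal future. So $\Sigma$ is tangent to $\mathcal N_c$ there and lies on its future side. The second derivative test for the optical function $c$ on $\Sigma$ shows that the expansion of $\Sigma$ along the generator is at least that of $\mathcal N_c$. This contradicts Lemma \ref{barrier}.

Hence $\Sigma\subset\{u\ge-200s_0\}$. Put
\[
\mathfrak t=x^0-\tfrac12\Big(1+\sum_{i=0}^3(x^i)^2\Big)^{1/2}.
\]
In Minkowski space this is a time function with uniformly timelike gradient. Its Hessian is negative definite, uniformly on every fixed ball. Both properties persist for $g$, because the perturbation is $O(\e)$ in $C^1_x$ and supported in a fixed ball. The mean curvature vector $\vec H$ of a trapped surface is past timelike. So
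\[
\Delta_\Sigma\mathfrak t=\tr_\Sigma\operatorname{Hess}\mathfrak t+\vec H(\mathfrak t)<0
\]
everywhere on $\Sigma$, where $\Delta_\Sigma$ is the Laplacian of $\Sigma$. This is impossible on a closed surface.
\end{proof}

\end{document}
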